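\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\vis}{\mathrm{vis}}
\newcommand{\er}{\hfill$\Diamond$}

\title{Almost toric bases of rational surfaces and their staircases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

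\begin{abstract}
Mutations of almost toric diagrams govern the known staircases in ellipsoid embedding problems. This paper classifies the bases of almost toric fibrations on all rational symplectic four-manifolds: two bases have symplectomorphic total spaces if and only if they are related by nodal trades and nodal slides. This was known for toric bases and for monotone diagrams. The same method determines exactly which ellipsoids can be exhibited as triangles at a corner of a base. It follows that, whenever a base has a corner, the ellipsoidal capacity function below the accumulation point is the supremum of the obstructions from perfect classes, and is realized by nodal slides. The proofs push the nodes ahead of a moving affine front and resolve their collisions by a descent on lattice polygons.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview and statement of main theorem}

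By a {\bf rational surface} we mean a closed symplectic four-manifold $(X,\om)$ diffeomorphic to $S^2\times S^2$ or to a blowup of $\CP^2$. Let $\Delta(s_1,s_2)$ be the triangle with vertices $(0,0),(s_1,0),(0,s_2)$, and let $E(s_1,s_2)$ be the corresponding open ellipsoid. The ellipsoidal capacity function of $X$ is
\[
c_X(z)=\inf\{\lambda \mid E(1,z)\text{ embeds symplectically in }(X,\lambda\om)\},\qquad z\ge 1.
\]
Put $\Vol=[\om]^2$ and $\Per=c_1\cdot[\om]$. Then $c_X(z)\ge V_X(z):=\sqrt{z/\Vol}$. When $c_X$ has infinitely many nonsmooth points, as McDuff--Schlenk \cite{MSch} found for $\CP^2$, one says that $X$ has a {\bf staircase}. Cristofaro-Gardiner--Holm--Mandini--Pires \cite{CHMP} showed in the toric setting that the steps can accumulate only at the solution $z=\acc(X)\ge1$ of
\begin{equation}\label{eq:acc}
\frac{1+z}{\Per}=V_X(z),
\end{equation}
and only if $c_X=V_X$ there. If $c_X>V_X$ at this point, $X$ is called {\bf blocked}.

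For the Hirzebruch surfaces $H_b=\CP^2(1)\#\overline{\CP}{}^2(b)$, Magill--McDuff--Weiler \cite{MMW}, building on \cite{BHM,MM}, found Cantor sets of parameters $b$ with staircases. These are organized by a tree of exceptional classes. That tree is matched by a tree of mutations of the moment trapezoid, from which Magill \cite{M1} built the embeddings needed in the proof. Almost toric fibrations play a similar role for monotone targets \cite{CV,CHMP}.

In all this work one starts from a particular diagram and finds suitable mutations by hand. Two general questions remain. Can every almost toric fibration of $X$ be reached from a given one? And do these fibrations account for all of $c_X$ up to the accumulation point? We answer both for arbitrary rational surfaces and arbitrary symplectic classes.

Call two almost toric bases {\bf equivalent} if they are related by finitely many nodal slides, nodal trades and their inverses, and integral affine isomorphisms. A mutation of a diagram is a special kind of nodal slide. Symington \cite{Sym} showed that these moves preserve the total space. Our main result is the converse.

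\begin{thm}\label{thm:main}
Let $B$ and $B'$ be bases of almost toric fibrations on rational surfaces $X$ and $X'$. Then $X$ and $X'$ are symplectomorphic if and only if $B$ and $B'$ are equivalent.

More precisely, every base is equivalent to one of the normal forms of \S\ref{ss:normal}, and the data of this normal form are read off from $[\om]$ by the table \eqref{eq:table}.
\end{thm}

For example, every almost toric base of $H_b$ is equivalent to the moment trapezoid. The theorem does not assume that the bases are presented by convex diagrams.

Symington conjectured that the toric fibrations of one manifold are connected through almost toric ones. Schmitz \cite{Sch} proved this by using the distance to the boundary to bring a toric base into a canonical form, and our normal forms are modelled on his. For monotone diagrams the statement amounts to the classification of T-polygons by Kasprzyk--Nill--Prince \cite{KNP}; see also Lutz \cite{Lu}. We use that classification. The existence of almost toric fibrations is studied by Li--Min--Ning \cite{LMN}. To our knowledge, uniqueness for general bases was open.

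\subsection{Further results}

Let $p\ge q\ge 1$ be coprime, and let $(W_i)$ be the integral weight expansion of $p/q$, so that $\sum W_i^2=pq$. As in \cite{MMW,MS1}, we call $\bE=(A;p,q)$ a {\bf perfect class} if $A\in H_2(X;\Z)$ and $A-\sum W_iE_i$ is an exceptional class in the corresponding blowup of $X$. Put
\[
\mu_{\bE}(z)=\frac{\min(p,qz)}{\om(A)},\qquad P_X(z)=\sup_{\bE\text{ perfect}}\mu_{\bE}(z).
\]
We have $c_X\ge P_X$. Indeed, $E(1,z)$ contains $E(\rho q,\rho p)$ for $\rho=\min(p,qz)/pq$. The latter is filled by balls of capacities $\rho W_i$ \cite{Mc}, and an exceptional class has positive area after these balls are blown up.

Suppose that $X$ has a base with a corner. Fix this corner and trade all the others for nodes. We say that $\Delta(s_1,s_2)$ is {\bf visible} if, after some nodal slides, the chart at the corner extends to an affine embedding of $\Delta(s_1,s_2)$ that misses the nodes. A visible triangle gives an embedding of $E(s_1,s_2)$ in $X$. Hence
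\[
c_X^{\vis}(z):=\inf\{\lambda\mid \Delta(1/\lambda,z/\lambda)\text{ is visible}\}\ \ge\ c_X(z).
\]

\begin{thm}\label{thm:vis}
For every base with a corner and every $z\ge1$,
\[
c_X^{\vis}(z)=\max\Bigl\{\frac{1+z}{\Per},\ P_X(z)\Bigr\}.
\]
If $z$ is rational and the second term is the larger, then the supremum $P_X(z)$ is attained. It is attained by a class whose exceptional sphere lies over a path from the corner to a node.
\end{thm}

\begin{cor}\label{cor:vis}
Suppose that $X$ has a base with a corner and that $\acc(X)$ is defined.
\begin{itemize}
\item[(i)] For $1\le z<\acc(X)$ we have $c_X(z)=c_X^{\vis}(z)=P_X(z)$.
\item[(ii)] $X$ is blocked if and only if some perfect class has $\mu_\bE>V_X$ at $\acc(X)$.
\item[(iii)] Let $\Delta$ be the triangle with $s_1+s_2=\Per$ and $s_1s_2=\Vol$. Then $X$ is not blocked if and only if $(1-\eps)\Delta$ is visible for every $\eps\in(0,1)$.
\item[(iv)] For every $b\in[0,1)$ and $1\le z\le\max\{6,\acc(H_b)\}$,
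\[
c_{H_b}(z)=\max\Bigl\{\frac{1+z}{3-b},\ P_{H_b}(z)\Bigr\}.
\]
\end{itemize}
\end{cor}

Part (ii) was proved for $H_b$ in \cite{MMW}, by listing all the perfect classes. Together with that list, part (iv) determines $c_{H_b}$ on the whole stated range, including the stretches between the steps.

\begin{rmk}
(i) Magill \cite{M2} proves a sharper form of part (iii) for $H_b$, in which convex diagrams converge to $\Delta$. She conjectures that this sharper form holds in general. In Corollary~\ref{cor:vis} the nodes may stay in the interior of the base, and we do not prove her conjecture as stated. Likewise, Theorem~\ref{thm:main} does not assert that two convex diagrams are related by mutations through convex diagrams alone.

(ii) Beyond the accumulation point, Theorem~\ref{thm:vis} in general gives only an upper bound for $c_X$.\er
\end{rmk}

\subsection{Nature of the proofs}

Both theorems come from one construction. We start with an affine function near the boundary of the base, or near a corner, and extend it inwards. Its level sets form a moving front, as in the tropical wave fronts of Mikhalkin--Shkolnikov \cite{MSh}. A node met by the front is carried along its eigenline. It acquires a positive integer index, the slope of the function along that line.

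For a toric base all the indices are $1$. In general they are arbitrary, and the difficulty is that nodes collide. We show in \S\ref{ss:mut} that any collision, of any number of nodes, can be resolved by slides that lower the total index, provided that some area remains ahead of the front. For two nodes this is a form of Mori's recursion, compare \cite{HTU,EU}. The general descent is in the spirit of the minimal polygons of \cite{KNP}.

The front that starts at the boundary therefore stops only when it has swept out the whole base, and this gives the normal form. The front that starts at a corner stops only when its two ends meet or when it finds a perfect class.

\section{Description of the height functions}

\subsection{Bases and slides}

We refer to \cite{Sym,Ev} for background. By Leung--Symington \cite{LS}, the base $B$ of an almost toric fibration on a rational surface is a disc. It has finitely many interior {\bf nodes}, which we take to be simple, and an integral affine structure on their complement. The boundary consists of straight rational edges that meet at Delzant corners.

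Each node lies on an {\bf eigenline}, which is fixed by the monodromy. The eigenline divides a neighborhood of the node into two affine half-discs. Our affine functions always have integral linear part, called the {\bf slope}. A function that is affine near a node is constant on the eigenline. {\bf Concave} means concave along straight segments that avoid the nodes.

Let $f$ be continuous, and affine on each side of a rational segment $\sigma$. Locally we can write $f=g-\kappa\max(0,\lambda)$, where $g$ is affine and $\lambda$ is a primitive affine function vanishing on $\sigma$. The integer $\kappa$ is the {\bf kink} of $f$. It is nonnegative exactly when $f$ is concave across $\sigma$.

A {\bf nodal slide} moves a node along an embedded segment $\sigma$ of its eigenline that avoids the boundary and the other nodes. We regard the underlying surface as fixed. The affine structure is unchanged off $\sigma$, and the transition across $\sigma$ is composed with a shear that fixes $\sigma$ pointwise. If $v$ is the primitive tangent vector in the direction of motion, then along $\sigma$
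\begin{equation}\label{eq:slide}
\kappa_{\rm new}=\kappa_{\rm old}-df(v).
\end{equation}
To check the sign, trade the corner of a quadrant for a node and slide the node in the direction $(1,1)$. The function $\min(x,y)$ has kink $1$ ahead of the node and is affine behind it.

We use the following standard facts from \cite{Sym}; see also \cite{Ev}.
\begin{itemize}
\item[(S1)] Equivalent disc bases have symplectomorphic total spaces.
\item[(S2)] Suppose that a standard triangle $\Delta(m,m)$ is embedded with one side on an edge of $B$. Removing it and gluing its other two sides is a symplectic blowup of size $m$. This creates a node at lattice distance $m$ from the edge, with eigenline parallel to the edge.
\item[(S3)] The preimage $D$ of $\p B$ is dual to $c_1$. The affine length of $\p B$ is $\Per$, and the area of $B$ is $\Vol/2$. If there are no corners, then $\chi(X)$ is the number of nodes, and for small $t$ the curve at lattice distance $t$ from $\p B$ has length $\Per-t\,D\cdot D$.
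\end{itemize}

\subsection{Height functions}

We treat two cases together.
\begin{itemize}
\item[(A)] $B$ has no corners, $Z=\p B$, and $\xi$ is the lattice distance to $\p B$, defined near $Z$.
\item[(B)] $B$ has exactly one corner $Z$, with chart $x,y\ge0$. Here $\xi=ax+by$, where $a,b$ are coprime positive integers.
\end{itemize}

\begin{definition}\label{def:height}
A {\bf height function of level $t>0$} is a continuous map $\phi:B\to[0,t]$ that equals $\xi$ near $Z$ and has the following properties on $U=\{\phi<t\}$.
\begin{itemize}
\item[(a)] $U$ contains finitely many disjoint {\bf ridges}. A ridge is a half-open embedded segment in the interior of $B$ that starts at a node and is an eigenline of every node on it. Along it, $\phi$ increases to $t$ with constant slope $p\ge1$, measured on the primitive tangent vector. The nodes on the ridge are called {\bf active} of {\bf index} $p$.
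\item[(b)] At a point of a ridge that is not a node, $\phi$ is affine on each side, and its kink is $p$ times the number of nodes on the ridge below that point.
\item[(c)] Off the ridges, $\phi$ is affine with primitive slope. This includes neighborhoods of the other nodes in $U$, which are called {\bf flat}. In case (B) we allow no flat nodes.
\end{itemize}
The set $R=\{\phi=t\}$ is the {\bf plateau}, and $R\cap\overline U$ is the {\bf front}. A height function $\phi'$ on the same base {\bf extends} $\phi$ if $\min(\phi',t)=\phi$.
\end{definition}

For small $t$, the function $\xi$ cut off at $t$ is a height function.

\begin{lemma}\label{lem:straight}
Let $\phi$ be a height function of level $t$, and let $0<t'<t$.
\begin{itemize}
\item[(i)] $\phi$ is concave.
\item[(ii)] After the active nodes are slid up their ridges past level $t'$, $\phi$ is still a height function, and it is affine on $\{\phi\le t'\}$. In case {\rm(A)} this set is an annulus whose level curves are straight. In case {\rm(B)} it is the triangle $\Delta(t'/a,t'/b)$.
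\item[(iii)] The plateau and its complement are connected.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\min(\phi,t')$ is locally concave by (b) and (c). Letting $t'\to t$ gives (i). By \eqref{eq:slide}, sliding an active node upwards removes its contribution to the kink behind it. This proves the first claim in (ii).

In case (B), $\phi$ is concave along $\p B$, and it is affine there wherever it is less than $t$. So $U\cap\p B$ consists of two disjoint {\bf legs} that start at $Z$ and have lengths $t/a$ and $t/b$.

In both cases $\phi$ has no local minimum off $Z$, and after the slides it is a proper submersion on $\{0<\phi\le t'\}$. So the level sets are circles in case (A), and arcs joining the two legs in case (B). In case (B) the developing map sends the legs to the axes and each level arc to the segment between them. This proves (ii).

The sets $\{\phi\ge t'\}$ are nested discs with connected complements, and their intersection is $R$. This proves (iii).
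\end{proof}

\begin{lemma}\label{lem:max}
Every height function is piecewise linear, and it extends to one that has no proper extension.
\end{lemma}

\begin{proof}
Fix $\phi_0$ and consider all its extensions $\phi$. Cover the complement of the nodes by finitely many bounded convex charts, using sectors at the nodes. A nonnegative concave function on such a chart is bounded by a constant times its value at a given interior point. Passing from chart to chart, we obtain a bound $\phi\le C$ that is independent of $\phi$.

Next we bound the slopes. If a straight segment extends a distance $r$ on both sides of a point, concavity bounds the derivative of $\phi$ along it at that point by $C/r$. Away from $\p B$, almost every point lies on two such segments in independent directions, with $r$ uniform. Near a node, take one segment parallel to the eigenline and one crossing it.

Near $Z$ the function is fixed. In case (B), near the rest of $\p B$, the same argument bounds the tangential derivative, and it bounds the inward derivative from below. The inward derivative is bounded above by its value on $\p B$. On the legs that value is given by the continuation of $\xi$ along $\p B$, and on the plateau it is at most $0$.

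The slopes are integral, so only finitely many occur in each chart. Thus on each chart $\phi$ is a minimum of finitely many affine functions, and the family of extensions is equicontinuous. The supremum of a chain of extensions is therefore continuous. It is a height function, because near each point of its set $U$ it agrees with a member of the chain. Zorn's lemma completes the proof.
\end{proof}

In particular, every ridge has an endpoint on the front.

\section{The front can be advanced}

\subsection{Mutations at a vertex}\label{ss:mut}

Let $\phi$ be a height function of level $t$. Let $c$ be a point of the front that is neither a node nor on $\p B$. We slide the nodes of all ridges ending at $c$ close to $c$, and work in the germ of the affine chart centered at $c$.

Let $N$ be the convex hull of the nonzero slopes of $\phi$ near $c$. It is a lattice polygon, possibly degenerate, with primitive vertices. Since $\phi$ is concave,
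\[
\phi=t+\min(0,\psi)\ \text{ near }c,\qquad\text{where }\ \psi(w)=\min_{n\in N}n(w).
\]
Consider an edge of $N$ with outward primitive normal $v$, and put $p=\max_{n\in N}n(v)$. If $p>0$, then the ray through $-v$ is a ridge of index $p$. If it carries $k$ nodes, then the edge has lattice length $kp$. Every ridge ending at $c$ arises in this way, and we call it {\bf the ridge with direction $v$}.

A {\bf mutation} of this ridge slides its top node through $c$ and a short way along the ray through $v$. By \eqref{eq:slide}, $\phi$ remains a height function. There are two possibilities.
\begin{itemize}
\item If $\psi(v)<0$, the node is again active. It lies on a ridge with direction $-v$ that ends at $c$, and its new index is $-\psi(v)$.
\item If $\psi(v)\ge0$, the node now lies in the plateau.
\end{itemize}
In both cases the chart at $c$ changes by a shear on one side of the line through $v$. The other nodes still lie on rays from $c$.

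\begin{lemma}\label{lem:descent}
Suppose that $\dim N=2$ and that $\psi(u)\ge0$ for some vector $u\ne0$. Then one of the following holds.
\begin{itemize}
\item[(i)] Some ridge, with direction $v$ and index $p$, has $|\psi(v)|<p$.
\item[(ii)] $N$ is a triangle with one side on the line $\{n\mid n(u)=0\}$. The other two sides correspond to ridges with $\psi(v)=-p$.
\end{itemize}
In particular, {\rm(i)} holds if $\psi(u)>0$.
\end{lemma}

\begin{proof}
Since $\dim N=2$, we have $\psi(v)<p$ for every ridge, and the maximum of $n(u)$ over $N$ is positive. If this maximum is attained along an edge, then that edge satisfies (i).

Otherwise it is attained at a vertex $n_*$. Let $v,v'$ be the normals of the edges at $n_*$, and write $u=\alpha v+\alpha'v'$ with $\alpha,\alpha'>0$. Put $p=n_*(v)$ and $p'=n_*(v')$. We may assume that $\alpha p\ge\alpha'p'$. Since $\alpha p+\alpha'p'>0$, we have $p>0$, so $v$ is the direction of a ridge. For every $n\in N$,
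\[
\alpha\, n(v)=n(u)-\alpha' n(v')\ \ge\ -\alpha'p'\ \ge\ -\alpha p .
\]
So $\psi(v)\ge-p$. If equality holds, then $\alpha p=\alpha'p'$, and $N$ contains the point with $n(u)=0$ and $n(v')=p'$. In that case the same argument applies to $v'$.

Thus, if (i) fails, $N$ contains all three vertices of the triangle
\[
\{n\mid n(u)\ge0,\ n(v)\le p,\ n(v')\le p'\}.
\]
Since $N$ lies in this triangle, (ii) holds.
\end{proof}

\begin{prop}\label{prop:pass}
Suppose that the plateau has interior points arbitrarily near $c$, and that at least two ridges end at $c$. Let $p_1,\dots,p_k$ be the indices of the nodes on these ridges. Then after finitely many mutations the following hold.
\begin{itemize}
\item[(i)] No ridge ends at $c$, so that $\phi=t+\min(0,n)$ near $c$ for a primitive slope $n$.
\item[(ii)] The $k$ nodes lie on rays from $c$ with primitive directions $w_i$ such that
\[
n(w_i)\ge0,\qquad \sum_i n(w_i)<\sum_i p_i .
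\]
\end{itemize}
\end{prop}

\begin{proof}
At every stage, the plateau near $c$ is a convex cone $C$ with nonempty interior, and $\psi>0$ on this interior. If $\dim N=2$, we mutate a ridge given by Lemma~\ref{lem:descent}(i). If $N$ is a segment, there is a single ridge, with $\psi(v)=p$, and we mutate it. Each step either lowers the index of a node or moves a node into $C$. So the process ends, and then (i) holds.

To prove (ii) we assign weights to the $k$ nodes. An active node has weight equal to its index. Let $n_-$ and $n_+$ be the slopes of $\phi$ just outside the two boundary rays of $C$, continued linearly across $C$ in the current chart. Both are nonnegative on $C$. A node on a ray of $C$ with primitive direction $w$ has weight $\min(n_-(w),n_+(w))$. At the end $n_-=n_+=n$. So it suffices to show that no weight ever increases and that one weight decreases at the first step.

Suppose that a mutation ends outside $C$. Then it lowers the index of the moving node. It does not change the affine structure on $C$ or along the boundary rays of $C$, so the other weights are unchanged.

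Now suppose that it ends in $C$, on the ray through $v$. The new weight of the moving node is $\min(n_-(v),n_+(v))$, which is at most $p$. Equality means that $n_-$ and $n_+$ both lie on the edge of $N$ with normal $v$, and this happens only if there is a single ridge.

It remains to consider the nodes already in $C$. The continuation of $n_-$ is unchanged between its own boundary ray and the ray through $v$. By \eqref{eq:slide}, the new continuation has kink $n_-(v)\ge0$ along that ray in the old chart. So beyond that ray it is no larger than the old continuation. The same holds for $n_+$. Hence these weights do not increase.
\end{proof}

\subsection{Maximal height functions}

The {\bf complexity} of a pair $(B,\phi)$ is
\[
\bigl(\text{number of nodes in the plateau},\ \ \text{sum of the indices of the active nodes}\bigr),
\]
ordered lexicographically. Among all bases obtained from a given one by slides, and all height functions on them, choose a pair of least complexity. Extending $\phi$ cannot raise the complexity. So by Lemma~\ref{lem:max} we may also assume that $\phi$ has no proper extension. We call such a pair {\bf terminal}.

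\begin{prop}\label{prop:terminal}
Let $(B,\phi)$ be terminal, of level $t$.
\begin{itemize}
\item[(i)] In case {\rm(A)}, the plateau is a point or a straight arc. The point, or the ends of the arc, are not nodes. Any node on the arc has the arc as its eigenline.
\item[(ii)] In case {\rm(B)}, at least one of the following holds:
\begin{itemize}
\item[($\alpha$)] $t/a+t/b=\Per$;
\item[($\beta$)] a ridge ends at the end of a leg;
\item[($\gamma$)] after some mutations, there is a node on the front near which the front is its eigenline.
\end{itemize}
\end{itemize}
\end{prop}

\begin{proof}
{\it Step 1: nodes on the front.} Suppose that $\phi$ decreases along one of the two eigenrays of such a node. Slide the node a short way down that ray. By \eqref{eq:slide} it becomes active, so the complexity drops. This is impossible.

Thus $\phi=t$ along the eigenline near the node. On each of the two half-discs, concavity then forces $\phi$ to depend only on the distance to the eigenline. So near the node the plateau is the eigenline or a half-disc, and no ridge ends there.

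Away from the nodes the plateau is locally convex. Its local dimension is therefore locally constant, and hence constant by Lemma~\ref{lem:straight}(iii). In case (A), a plateau of dimension $1$ is not a circle, since its complement is connected. So (i) follows once we exclude dimension $2$.

\smallskip
{\it Step 2: the boundary in case {\rm(B)}.} Assume that none of ($\alpha$), ($\beta$), ($\gamma$) holds. Then the ends of the legs are distinct, and they are joined by an arc $J\subset\p B$ that lies in the plateau.

Near the end of a leg, the plateau is a convex cone containing a ray of $J$. No ridge ends there, so on the complement of this cone $\phi$ is a single affine function, whose level lines are transverse to $\p B$. Hence the plateau has dimension $2$. Near an interior point of $J$, concavity shows that $\phi$ depends only on the distance to $\p B$. Since the plateau has dimension $2$, $\phi$ is constant there. So the front meets $\p B$ only at the ends of the legs.

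\smallskip
{\it Step 3: advancing the front.} Suppose that the plateau has dimension $2$. Apply Proposition~\ref{prop:pass} at every point where two or more ridges end. We define a function $\phi'$ on a neighborhood of the front in $R$, as follows.
\begin{itemize}
\item Across the straight parts of the front, including any nodes on them, continue $\phi$ affinely.
\item Where a single ridge ends, put $\phi'=t+\psi$. This prolongs the ridge.
\item At a point $c$ treated by Proposition~\ref{prop:pass}, the rays $w_i$ divide the plateau into sectors. Let $\phi'$ be affine on each sector and equal to $t+n$ near $c$.
\end{itemize}
In the last case $\phi'$ does not depend on where the nodes sit on their rays. By \eqref{eq:slide}, its kink along a ray increases by $n(w_i)$ at each node, and its slopes are primitive.

These definitions agree on overlaps, and $\phi'>t$ off the front. Choose $\eps>0$ small, and then slide the nodes on the rays $w_i$ towards $c$ until they lie below level $t+\eps$. Define a function that equals $\phi$ on $U$, equals $\min(\phi',t+\eps)$ near the front in $R$, and equals $t+\eps$ on the rest of $R$.

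This is a height function of level $t+\eps$. A node with $n(w_i)>0$ is active of index $n(w_i)$. The nodes with $n(w_i)=0$, and the nodes that were on the front, are flat. In case (B) there are no such nodes, because ($\gamma$) fails.

If Proposition~\ref{prop:pass} was used, the complexity has dropped. If it was not used, the base is unchanged and we have found a proper extension of $\phi$. Both are impossible. This proves (i) and (ii).
\end{proof}

\section{Proof of main theorems}

\subsection{Normal forms}\label{ss:normal}

Given any base, trade all its corners and pass to a terminal pair $(B,\phi)$ in case (A). Write $H$ for the level. We now simplify the base near the plateau.

\smallskip\noindent
{\bf The plateau is a point $c$.} Then $N$ contains the origin in its interior and has primitive vertices. Each edge has lattice length $kp$, where $p$ is its lattice distance from the origin and $k$ is a positive integer. Such a polygon is called a {\bf T-polygon}. The sum $\nu$ of the integers $k$ is the number of active nodes.

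Every mutation at $c$ keeps the moving node active. It shortens the edge with normal $v$ by $p$ and lengthens the opposite face by $-\psi(v)$. This is exactly the mutation of polygons in the following theorem.

\begin{thm}[Kasprzyk--Nill--Prince \cite{KNP}]\label{thm:KNP}
Up to mutation and the action of ${\rm GL}_2(\Z)$ there are exactly ten T-polygons. There is one for each $\nu\in\{3,5,6,\dots,11\}$. There are two with $\nu=4$, namely the fan polygons of $H_{1/3}$ and of $S^2\times S^2$.
\end{thm}

We refer to the last of these as the {\bf square}.

\smallskip\noindent
{\bf The plateau is an arc.} We call it the {\bf spine}, and write $L>0$ for its affine length. Along the spine $\phi$ has slopes $\pm n$, with $n$ primitive. So no ridge ends at an interior point of the spine. At an end $c$, the polygon $N$ has dimension $2$, and the segment $[-n,n]$ is one of its edges.

\begin{lemma}\label{lem:end}
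After mutations at $c$, there are coordinates in which the spine is the positive $y$-axis and
\[
\phi=H+\min(x,\,-x,\,y+ex)
\]
near $c$, for some $e\in\Z$. Further slides change $e$ by any even integer. If there is a node on the spine, they change $e$ by any integer. Here $e$ is measured in a fixed chart along the side $x\ge0$ of the spine.
\end{lemma}

\begin{proof}
Use mutations at $c$ to minimize the sum of the indices of the nodes whose ridges end at $c$. A mutation with $\psi(v)=0$ puts the node on the spine and lowers this sum. Apply Lemma~\ref{lem:descent} with $u$ pointing along the spine. By minimality, $N$ is a triangle with base $[-n,n]$, and mutating either of its two ridges preserves the index.

Suppose that one of these ridges carries two or more nodes. After one of them is mutated, the new polygon has two parallel edges. Then Lemma~\ref{lem:descent}(i) applies, contrary to minimality. So each ridge carries one node.

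Take $n=(1,0)$, and let $(e,h)$ be the apex of $N$, with $h>0$. Each of the two upper sides spans with the origin a triangle of area $h/2$. For a side of index $p$ this area is $p^2/2$. So both ridges have the same index $p$, and $h=p^2$. The two sides have lattice length $p$, so
\[
\gcd(e-1,p^2)=\gcd(e+1,p^2)=p .
\]
Thus $p$ divides $2$. If $p=2$, then $e$ is odd and one of $e\pm1$ is divisible by $4$, which is impossible. So $p=1$, and $\phi$ has the stated form.

Now mutate the ridge that lies on the ray through $(1,-e-1)$. Keep the chart on the side $(e+1)x+y>0$, which contains the spine. By \eqref{eq:slide}, the apex $(e,1)$ is replaced by $(e+2,1)$.

If there is a node on the spine, first slide it through $c$ in the direction $(0,-1)$, keeping the chart on $x>0$. The polygon becomes $\conv\{\pm n,(e,1),(e+1,1)\}$. The same mutation as before turns it into $\conv\{\pm n,(e+1,1),(e+2,1)\}$. Sliding the node on the ray $(0,-1)$ back to the spine leaves the apex $(e+1,1)$. All these moves are reversible.
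\end{proof}

Apply the lemma at both ends of the spine. In a chart along the side $x\ge0$, the third affine functions at the two ends are $y+ex$ and $L-y+e'x$. The {\bf twist} $e+e'$ does not depend on the choice of this chart. We may arrange that it is $0$ or $1$, and that it is $1$ if there is a node on the spine.

Let $m_1\ge\dots\ge m_r$ be the levels of the flat nodes, where a node on the spine counts as flat of level $H$. We have reached one of three {\bf normal forms}.
\begin{itemize}
\item[(a)] The plateau is a point, and $N$ is not equivalent to the square. The data are $H$, $\nu$ and the levels $m_i<H$.
\item[(b)] The plateau is a spine of twist $1$. The data are $H$, $L>0$ and the levels $m_i\le H$.
\item[(c)] The plateau is a spine of twist $0$, or it is a point and $N$ is the square, in which case we put $L=0$. The data are $H$, $L\ge0$ and the levels $m_i<H$.
\end{itemize}

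\begin{lemma}\label{lem:data}
Two normal forms of the same type and with the same data are equivalent.
\end{lemma}

\begin{proof}
In type (a), use Theorem~\ref{thm:KNP} to make the two polygons agree. Choose $t'<H$ above all the levels $m_i<H$. Slide the active nodes to corresponding positions above level $t'$, and slide any nodes on the spines to corresponding positions. The sets $\{\phi\ge t'\}$ are then isomorphic by a map that preserves $\phi$.

By Lemma~\ref{lem:straight}(ii), the rest of each base is an annulus on which $\phi$ is affine. Between consecutive levels $m_i$ the isomorphism extends downwards by affine continuation. At a level $m_i$, the level circle is the eigenline of the nodes on it. Slide these nodes along the circle until their positions correspond; this does not change the part above the circle. The two bases then have the same monodromy at corresponding nodes, so the isomorphism extends across the circle. Continuing in this way, we reach the boundary.
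\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

One direction is (S1). For the other, we identify the total space of each normal form.

Write $(\lambda;\delta_1,\dots,\delta_k)$ for the blowup of $\CP^2$ in which the line has area $\lambda$ and the exceptional spheres have areas $\delta_i$. This vector is {\bf reduced} if $\delta_1\ge\dots\ge\delta_k>0$ and $\delta_1+\delta_2+\delta_3\le\lambda$, where missing entries count as $0$. Every symplectic form on a blowup of $\CP^2$ is described by a unique reduced vector, and this vector is a symplectic invariant; see Karshon--Kessler \cite{KK} and Li--Liu \cite{LL}.

Take a flat node of lowest level $m$. Join it to $\p B$ by a straight segment along which $\phi$ has slope $1$ and which misses the other nodes. For a node on the spine, take this segment on the side $x<0$. Cut along the segment and insert a triangle $\Delta(m,m)$. The result is a normal form with one flat node fewer and otherwise the same data, except that a spine may have lost its last node. By (S2), the old total space is a blowup of the new one, of size $m$. Repeating this, we see that $X$ is a blowup, with sizes $m_1,\dots,m_r$, of the total space $X_0$ of a normal form with no flat nodes.

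In types (b) and (c), Lemma~\ref{lem:data} shows that the base of $X_0$ is equivalent to a Delzant trapezoid or rectangle. Hence
\[
X_0=(3H+L;\,H+L)\ \text{ in type (b)},\qquad X_0=S^2(2H)\times S^2(2H+L)\ \text{ in type (c)}.
\]

In type (a), slide the active nodes towards the plateau. The length of the level curve $\phi=t$ is an affine function of $t$ that vanishes at $t=H$. By (S3) it equals $d(H-t)$, where $d=c_1^2>0$. So $c_1\cdot[\om]=dH$ and $[\om]^2=dH^2$ on $X_0$. Since $b^+=1$, the equality $(c_1\cdot[\om])^2=c_1^2\,[\om]^2$ forces $[\om]=Hc_1$. Also $\chi(X_0)=\nu$, and for $\nu=4$ Theorem~\ref{thm:KNP} excludes $S^2\times S^2$. Thus $X_0=(3H;H^{\times(\nu-3)})$.

After blowing up we obtain the following table. The last column is a condition satisfied by the vector.
\begin{equation}\label{eq:table}
\begin{array}{c|l|l}
\text{type}&(\lambda;\delta_1,\delta_2,\dots)&\text{condition}\\ \hline
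\text{(a)}&(3H;\,H^{\times(\nu-3)},m_1,\dots,m_r)&3\delta_1\le\lambda\\
\text{(b)}&(3H+L;\,H+L,m_1,\dots,m_r)&\delta_1+2\delta_2\le\lambda<3\delta_1\\
\text{(c), }r\ge1&(4H+L-m_1;\,2H+L-m_1,\,2H-m_1,m_2,\dots,m_r)&\lambda<\delta_1+2\delta_2
\end{array}
\end{equation}
The remaining case is type (c) with $r=0$. There $X=S^2(2H)\times S^2(2H+L)$, and the areas of the two factors are symplectic invariants.

Each vector in the table is reduced. The three conditions are mutually exclusive, so the vector determines the type. It also determines the data. In type (a), $H=\lambda/3$ and $\nu-3$ is the number of entries $\delta_i$ equal to $H$. In types (b) and (c), $H=(\lambda-\delta_1)/2$, and the remaining data can then be read off.

Hence symplectomorphic total spaces have normal forms of the same type and with the same data. These are equivalent by Lemma~\ref{lem:data}. \qed

\subsection{Proof of Theorem~\ref{thm:vis} and Corollary~\ref{cor:vis}}

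We first recall how a node gives a perfect class. This is the construction of visible curves of Symington \cite{Sym} and McDuff--Siegel \cite{MS2}.

\begin{lemma}\label{lem:sphere}
Let $p,q>0$ be coprime. Suppose that an embedded path runs from the corner to a node, avoiding the other nodes and the rest of $\p B$. Suppose also that the continuation of $f=px+qy$ increases along the path, and that $f$ equals a constant $\alpha$ on the eigenline of the node. Then there is a perfect class $(A;\max(p,q),\min(p,q))$ with $\om(A)=\alpha$.
\end{lemma}

\begin{proof}
Make small toric blowups at the corner, following the Euclidean algorithm for $(p,q)$, until there is an edge on a line $f=\eps$. Let the path start in the interior of this edge.

The function $f$ is affine near the whole path, including the node. So it generates a circle action over a neighborhood of the path. This action fixes the sphere over the edge, and it has a fixed point with weights $(1,-1)$ over the node. A smooth family of orbits on which $f$ increases from $\eps$ to $\alpha$ closes up to an embedded symplectic sphere of area $\alpha-\eps$.

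This sphere meets the preimage of the boundary once, transversely and positively. So $c_1=1$ on it, and it is exceptional. Of the curves created by the blowups it meets only the last one. Hence its class is $A-\sum W_iE_i$, where $(W_i)$ is the integral weight expansion. Letting the sizes of the blowups tend to zero gives $\om(A)=\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vis}]
The two legs of a visible triangle embed in $\p B$ and meet only at the corner. Hence $c_X^{\vis}(z)\ge(1+z)/\Per$. We also have $c_X^{\vis}\ge c_X\ge P_X$.

Both sides of the asserted formula are nondecreasing in $z$, and they are nonincreasing after division by $z$. So both are continuous, and it suffices to prove the reverse inequality for rational $z=a/b$.

Take a terminal pair in case (B) for $\xi=ax+by$. Let $t$ be its level and put $\lambda=a/t$, so that $\Delta(t/a,t/b)=\Delta(1/\lambda,z/\lambda)$. By Lemma~\ref{lem:straight}(ii), every smaller multiple of this triangle is visible. Thus $c_X^{\vis}(z)\le\lambda$. We go through the alternatives of Proposition~\ref{prop:terminal}(ii).

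If ($\alpha$) holds, then $\lambda=(1+z)/\Per$.

Suppose that ($\beta$) holds, say at the end $(t/a,0)$ of the horizontal leg. Take the ridge adjacent to that leg. As the active nodes are slid upwards, its lowest node traces a straight segment in the triangle $\Delta(t/a,t/b)$ that tends to the vertex $(t/a,0)$. So its direction is $(q,-p)$, with $p,q>0$ coprime. Since $\xi$ increases along the segment, $aq>bp$. The eigenline is therefore
\[
px+qy=pt/a=\min(pt/a,\,qt/b).
\]
Slide all the other active nodes higher than this one. Then Lemma~\ref{lem:sphere} applies to the straight path from the corner to the node. The vertical leg is treated in the same way.

Suppose that ($\gamma$) holds. No ridge ends at the node in question. Follow a short path down from it to some level $t'$, avoiding the ridges. Slide the active nodes above level $t'$, and continue the path straight to the corner. Lemma~\ref{lem:sphere} applies with $(p,q)=(a,b)$ and $\alpha=t$.

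In each of the last two cases we obtain a perfect class $\bE$ with
\[
\om(A)=\min(pt/a,\,qt/b)=\min(p,qz)/\lambda .
\]
If $p\ge q$, this says that $\lambda=\mu_\bE(z)$. If $p<q$, then $\min(p,qz)\le\min(q,pz)$ because $z\ge1$, so $\lambda\le\mu_\bE(z)$. In either case
\[
c_X^{\vis}(z)\le\lambda\le\mu_\bE(z)\le P_X(z)\le c_X^{\vis}(z).
\]
This proves the formula. If $P_X(z)>(1+z)/\Per$, then ($\alpha$) cannot hold, so the class $\bE$ just constructed attains the supremum.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vis}]
Theorem~\ref{thm:vis} gives
\[
\max\{V_X,P_X\}\ \le\ c_X\ \le\ c_X^{\vis}=\max\Bigl\{\frac{1+z}{\Per},\,P_X\Bigr\}.
\]
For $1\le z<\acc(X)$ we have $(1+z)/\Per<V_X(z)$. So the maximum on the right equals $P_X(z)$, and (i) follows.

At $z=\acc(X)$ the two outer terms are equal by \eqref{eq:acc}. This gives (ii). It also gives (iii), because the legs of $\Delta$ are $1/V_X(z)$ and $z/V_X(z)$. The order of the legs does not matter, since the formula in Theorem~\ref{thm:vis} is unchanged when the two axes at the corner are swapped.

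For (iv), note that $H_b$ is toric, that $\Per=3-b$, and that $\acc(H_b)\ge3+2\sqrt2>5$. It remains only to consider $5\le z\le6$. There the exceptional class $3L-E_0-2E_1-E_2-\dots-E_6$ gives $c_{H_b}(z)\ge(1+z)/(3-b)$, as noted in \cite{BHM,MMW}. Hence the upper bound $c_{H_b}^{\vis}$ is attained on this interval as well.
\end{proof}

\end{document}
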